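\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\large\bf Resonant Networks and Unbounded Sobolev Orbits for the\\ Zakharov-Kuznetsov Equation on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Generic smooth solutions of the Zakharov-Kuznetsov equation on $\R^2$ are shown to be unbounded in $H^s$ for every $s>1$. The range is sharp. The result follows from a dual cascade: there are arbitrarily small data, concentrated at unit frequency, which send almost all of their energy to arbitrarily high frequencies and almost all of their mass to arbitrarily low ones. The main difficulty is that, by the Loomis-Whitney inequality, small transversal waves separate before they can interact strongly. We use resonant triads with collinear group velocities to bend the paths of wave packets, so that a transversal interaction is repeated many times.
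\end{abstract}

\section{Introduction}

We study the long time behaviour of real-valued solutions to the Zakharov-Kuznetsov equation (ZK)
\begin{equation}\label{ZK}
\left\{\begin{aligned}
&\partial_tu+\partial_{x_1}(\Delta u+u^2)=0,\qquad x=(x_1,x_2)\in\R^2,\ t\in\R,\\
&u(0,x)=u_0(x)\in H^s(\R^2).
\end{aligned}\right.
\end{equation}
This model of ion-acoustic waves in a magnetic field goes back to \cite{ZK}, and was derived rigorously from the Euler-Poisson system in \cite{LLS}. Its flow preserves the mass and the energy,
$$M(u)=\int_{\R^2}u^2\,dx,\qquad E(u)=\int_{\R^2}\frac12|\nabla u|^2-\frac13u^3\,dx,$$
which together bound the $H^1$ norm for all time.

The Cauchy problem is well understood. Faminskii \cite{F} proved global well-posedness in the energy space. The local theory was extended to $s>\frac12$ by Gr\"unrock and Herr \cite{GH} and by Molinet and Pilod \cite{MP}, and to $s>-\frac14$ by Kinoshita \cite{Kin}. Shan, Wang and Zhang \cite{SWZ} obtained global solutions for $s>-\frac1{13}$. From this theory we need only that, for every $s\ge1$, problem \eqref{ZK} has a global solution $u\in C(\R;H^s)$, and that $u_0\mapsto u(t)$ is continuous on $H^s$.

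Whether the norms above the energy remain bounded is a different matter. For the periodic Schr\"odinger equation this question was raised by Bourgain \cite{B}. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found arbitrarily large finite growth on $\mathbb T^2$. Unbounded orbits were constructed by Hani \cite{Hani} for modified nonlinearities, by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on $\R\times\mathbb T^2$, and recently by Chen \cite{Chen1} on $\mathbb T^2$. On the real line they exist for the Szeg\H o equation \cite{Poc,GP} and the half-wave equation \cite{Chen2}. In these examples waves stay in contact because the domain has compact directions, or because the linear flow does not disperse.

Neither reason is present for \eqref{ZK}. C\^ote and Valet \cite{CV} asked what happens to the higher norms of its solutions, and proved the upper bound
$$\|u(t)\|_{H^s}\lesssim(1+|t|)^{\beta},\qquad\beta>\frac{s-1}2,$$
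for integers $s\ge2$. To our knowledge there was no result in the opposite direction. It was not even known whether $\sup_t\|u(t)\|_{H^s}$ can be large when $\|u_0\|_{H^s}$ is small.

Our main result is that unbounded orbits exist and are generic.

\begin{theorem}\label{main}
Let $1<r\le\infty$. For all $u_0$ in a dense $G_\delta$ subset of $H^r(\R^2)$, the solution of \eqref{ZK} satisfies
$$\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty\qquad\text{for every real }s\in(1,r].$$
\end{theorem}

It is a consequence of the following statement on finite time intervals.

\begin{theorem}\label{dual}
Let $\mu,\eps>0$ and $1\le r,R<\infty$. There are $u_0\in C_c^\infty(\R^2)$ and $t_0>0$ such that
$$\big|\,\||D|^su_0\|_{L^2}-\mu\,\big|<\eps\qquad\text{for }s=0,1,r,$$
while the solution of \eqref{ZK} satisfies
$$\|1_{\{|D|>R\}}\nabla u(t_0)\|_{L^2}>\mu-\eps,\qquad\|1_{\{|D|<1/R\}}u(t_0)\|_{L^2}>\mu-\eps.$$
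\end{theorem}

\begin{remark}
The condition $s>1$ cannot be relaxed, since the $H^1$ norm is bounded. By density, the zero solution and the solitary waves, which are orbitally stable in $H^1$ \cite{dB}, are unstable in every $H^s$ with $s>1$. Theorem \ref{dual} is a deterministic form of the dual cascade of two-dimensional turbulence \cite{Fj}. We do not obtain a rate of growth, and we do not claim that the upper limit in Theorem \ref{main} is a limit.
\end{remark}

The solutions are built from finitely many wave packets, which travel along lines in space-time and meet in resonant triples. We measure a packet by its action, which is proportional to its mass. If three packets of small action $n$ have non-collinear velocities, they exchange an action of order at most $n^{3/2}$. This is the Loomis-Whitney inequality \cite{LW}, whose nonlinear version underlies \cite{Kin,SWZ}. Splitting each wave into $J$ packets does not help. Three families of $J$ lines in independent directions have at most $J^{3/2}$ triple points, so the total exchange is still of order $J^{3/2}(n/J)^{3/2}\ll n$.

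However, the dispersion relation of ZK has resonant triads with collinear velocities. They are the zeros of one factor of the transversality determinant analysed in \cite{Kin,SWZ}. Near such a triad, arbitrarily small packets can merge and split almost completely. A periodic sequence of mergers and splittings, which we call a glider, carries a packet at a mean velocity different from its group velocity. We choose this mean velocity to be collinear with the velocities of the other two members of a transversal triad. The number of triple points then rises to $J^2$, and the exchange can be almost completed. Each such exchange raises the frequency of the main wave a little and emits a long wave.

To realize this scheme, a packet must reach every collision with the right shape, and unintended collisions must be avoided. We achieve both by means of auxiliary long waves of negligible mass, which act as mirrors.

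\textbf{Organization of the paper.} Section 2 contains the geometry of resonances and the facts we need about the three-wave system. In Section 3 we define networks of packets and deduce both theorems from three propositions. The first, on geometric optics, is proved in Section 4. The second, which constructs the cascade at the level of networks, is proved in Section 5. The third, which shows that every network can be realized, is proved in Section 6.

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The Fourier transform is unitary, $\|\cdot\|$ is the norm of $L^2(\R^2)$, and $H^\infty=\bigcap_sH^s$ has its Fr\'echet topology. A subset of $C_c^\infty$ is called bounded if its elements are supported in a common ball and are uniformly bounded in each $C^k$.

\section{Resonant triads and some estimates}

We use only one estimate for the equation itself.

\begin{lemma}\label{stab}
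Let $u,\tilde u\in C^1([0,t_0];H^\infty)$ be real, where $u$ solves \eqref{ZK} and $\tilde u(0)=u(0)$. Put $f=\partial_t\tilde u+\partial_{x_1}(\Delta\tilde u+\tilde u^2)$. Then
$$\|u(t_0)-\tilde u(t_0)\|\le\exp\Big(\int_0^{t_0}\|\partial_{x_1}\tilde u\|_{L^\infty}dt\Big)\int_0^{t_0}\|f\|\,dt.$$
\end{lemma}
{\bf Proof.} The difference $w=u-\tilde u$ satisfies $\frac12\frac d{dt}\|w\|^2=-\int w^2\partial_{x_1}\tilde u-\int fw$. Apply Gronwall's inequality. \hfill$\Box$

\medskip
As in \cite{GH}, we use symmetric coordinates for frequencies, and write $\zeta=[\xi,\eta]$ for the vector $(\xi+\eta,\sqrt3(\xi-\eta))$. The linear waves are $e^{i(\zeta\cdot x+\omega(\zeta)t)}$, where
$$p(\zeta)=\xi+\eta,\qquad\omega(\zeta)=p(\zeta)|\zeta|^2=4(\xi^3+\eta^3).$$
Let $v=-\nabla\omega$ be the group velocity and $V(\zeta)=(1,v(\zeta))\in\R^3$ the corresponding direction in space-time. In suitable fixed linear coordinates on the plane of velocities,
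$$v(\zeta)=(\xi^2,\eta^2).$$
These coordinates are meant whenever a velocity is written as a pair. The resonance function is
$$\Omega(\zeta,\zeta')=\omega(\zeta+\zeta')-\omega(\zeta)-\omega(\zeta')=12\big(\xi\xi'(\xi+\xi')+\eta\eta'(\eta+\eta')\big).$$

\begin{definition}
A frequency is \emph{regular} if $\xi+\eta>0$ and $\xi\eta(\xi-\eta)\ne0$. A \emph{triad} $(\zeta_0;\zeta_1,\zeta_2)$ consists of three regular, pairwise non-parallel frequencies with $\zeta_0=\zeta_1+\zeta_2$ and $\Omega(\zeta_1,\zeta_2)=0$. Writing $p_j,v_j,V_j$ for the values at $\zeta_j$, we set
$$\tau=\frac{|\det(V_0,V_1,V_2)|}{4p_0p_1p_2}.$$
The triad is \emph{transversal} if $\tau>0$.
\end{definition}

Expanding the determinant gives the factorization used in \cite{Kin,SWZ}: for a constant $c\neq0$,
\begin{equation}\label{det}
\det(V_0,V_1,V_2)=c\,(\xi_1\eta_2-\xi_2\eta_1)(\xi_0\eta_0+\xi_1\eta_1+\xi_2\eta_2).
\end{equation}

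\begin{lemma}\label{triad}
{\rm(i)} For every triad, the numbers $\Omega(\zeta_j,\zeta_j)$, $\Omega(\zeta_1,-\zeta_2)$, $\Omega(\zeta_0,\zeta_1)$ and $\Omega(\zeta_0,\zeta_2)$ are nonzero.

{\rm(ii)} Every triad is a limit of transversal triads.
\end{lemma}
{\bf Proof.} (i) We have $\Omega(\zeta,\zeta)=6\omega(\zeta)$. If $\Omega(\zeta,\zeta')=\Omega(\zeta,-\zeta')=0$ for regular $\zeta,\zeta'$, then the nonzero vector $(\xi\xi',\eta\eta')$ is orthogonal to $(\xi,\eta)$ and to $(\xi',\eta')$, so $\zeta$ and $\zeta'$ are parallel. Since $\Omega(\zeta_1,\zeta_2)=\Omega(\zeta_0,-\zeta_1)=\Omega(\zeta_0,-\zeta_2)=0$, the claim follows.

(ii) Fix $\zeta_0$ and write $\zeta_{1,2}=\frac12[\xi_0(1\pm X),\eta_0(1\pm Y)]$. The resonance condition is the nondegenerate conic $\xi_0^3X^2+\eta_0^3Y^2=\xi_0^3+\eta_0^3$. By \eqref{det}, a triad has $\tau=0$ only if $XY=-3$, which happens at finitely many points of this conic. \hfill$\Box$

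\medskip
Next we describe the triads containing a long wave. For regular $\zeta$ let
$$\Gamma(\zeta)=\{\zeta':\ \omega(\zeta')-\omega(\zeta)=\omega(\zeta'-\zeta)\}=\{\zeta':\ \xi\xi'(\xi'-\xi)+\eta\eta'(\eta'-\eta)=0\}.$$
This is a nondegenerate conic through $\zeta$ with centre $\zeta/2$, and the relation $\zeta'\in\Gamma(\zeta)$ is symmetric. Near $\zeta$ it consists of the points $\zeta+k$, where $k=k(\zeta,\sigma)$ is analytic in a small parameter $\sigma$. Locally uniformly in $\zeta$,
\begin{equation}\label{exp}
\begin{gathered}
k=\sigma[-\eta^2,\xi^2]+O(\sigma^2),\qquad p(k)=\sigma(\xi^2-\eta^2)+O(\sigma^2),\qquad v(k)=O(\sigma^2),\\
v(\zeta+k)=v(\zeta)+\sigma d+O(\sigma^2),\quad d=2\xi\eta(-\eta,\xi),\quad\det(d,v(\zeta))=-2\xi\eta(\xi^3+\eta^3)\ne0.
\end{gathered}
\end{equation}

\begin{lemma}\label{nb}
Let $\zeta_*$ be regular and let $\mathcal W$ be a sufficiently small open neighbourhood of $\zeta_*$.
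\begin{itemize}
\item[\rm(i)] Any two distinct points $\zeta,\zeta'\in\mathcal W$ with $\zeta'\in\Gamma(\zeta)$ are, in some order, the members $\zeta_0,\zeta_1$ of a triad with $\tau\sim1$. We call them \emph{neighbours}, and call $\zeta_2=\pm(\zeta'-\zeta)$ the \emph{pump frequency}.
\item[\rm(ii)] Let $\mathcal S$ be a finite set of nonzero velocities and $k=k(\zeta_*,\sigma)$. For all small $\sigma\ne0$, the velocities $v(\zeta_*+k)$ and $v(k)$ are in \emph{general position} with respect to $\mathcal S$. This means that they are distinct, lie outside $\mathcal S$, and belong to no collinear triple of distinct points of $\mathcal S\cup\{v(\zeta_*+k),v(k)\}$.
\item[\rm(iii)] There is a neighbourhood $\mathcal U$ of $\zeta_*$ every point of which can be reached from $\zeta_*$ by four steps between neighbours in $\mathcal W$.
\end{itemize}
\end{lemma}
{\bf Proof.} (i) Choose the sign so that $p(\zeta_2)>0$. By \eqref{exp}, $\zeta_2$ is regular and not parallel to $\zeta$, and both $p_2$ and $|\det(V_0,V_1,V_2)|$ are comparable to $|\sigma|$.

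(ii) The preimage of a line under $v$ has an equation $a\xi^2+b\eta^2=c$. It cannot contain an arc of a nondegenerate conic centred at $\pm\zeta_*/2$. So neither of the analytic curves $\sigma\mapsto v(\zeta_*+k)$, $\sigma\mapsto v(k)$ lies on a line, and each avoids any given line for small $\sigma\neq0$. Moreover, for $w\in\mathcal S$,
$$\det\big(v(\zeta_*+k)-v(k),\,w-v(k)\big)=\det(v(\zeta_*),w)+\sigma\det(d,w)+O(\sigma^2),$$
and the two coefficients do not both vanish.

(iii) Take a neighbour $\zeta'$ of $\zeta_*$. If $\zeta$ is any neighbour of $\zeta'$, the normal to $\Gamma(\zeta)$ at $\zeta'$ is $v(\zeta')-v(\zeta'-\zeta)$. By (ii), applied at $\zeta'$, there is a neighbour $\zeta''$ of $\zeta'$ such that $\Gamma(\zeta_*)$ and $\Gamma(\zeta'')$ cross transversally at $\zeta'$. For $\zeta$ near $\zeta_*$, the implicit function theorem gives $\zeta'''\in\Gamma(\zeta)\cap\Gamma(\zeta'')$ near $\zeta'$. The required path is $\zeta_*,\zeta',\zeta'',\zeta''',\zeta$. \hfill$\Box$

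\medskip
In slow variables $(T,X)\in\R\times\R^2$, the amplitudes of a triad obey the three-wave system
\begin{equation}\label{3a}
(\partial_T+v_0\cdot\nabla)a_0=-g\,a_1a_2,\quad(\partial_T+v_1\cdot\nabla)a_1=g\,a_0\bar a_2,\quad(\partial_T+v_2\cdot\nabla)a_2=g\,a_0\bar a_1,
\end{equation}
where $g=2\sqrt{p_0p_1p_2}$. For a transversal triad put $(T,X)=\sum_j\chi_jV_j$ and $q_j=ga_j$. With $\partial_j=\partial/\partial\chi_j$, the system becomes
\begin{equation}\label{3q}
\partial_0q_0=-q_1q_2,\qquad\partial_1q_1=q_0\bar q_2,\qquad\partial_2q_2=q_0\bar q_1.
\end{equation}
We denote by $f_j^\pm$ the limit of $q_j$ as $\chi_j\to\pm\infty$. It is a function of the other two variables. Thus before and after the interaction $a_j=F_j^\pm(X-Tv_j)$, where
\begin{equation}\label{env}
g\,F_j^\pm\Big(\sum_{i\ne j}\chi_i(v_i-v_j)\Big)=f_j^\pm,\qquad\|F_j^\pm\|^2=\tau\|f_j^\pm\|^2.
\end{equation}
We call $F_j^-$ and $F_j^+$ the incoming and outgoing \emph{envelopes}, and $\|F_j^\pm\|^2$ their \emph{actions}. For background on \eqref{3a} see \cite{R}.

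\begin{lemma}\label{scat}
{\rm(i)} For smooth data $f_j^-$ supported in $[-\rho,\rho]^2$, system \eqref{3q} has a unique smooth solution such that $q_j$ is supported in the tube $\{|\chi_i|\le\rho\text{ for }i\ne j\}$. It satisfies $q_j=f_j^\pm$ for $\pm\chi_j\ge\rho$. The map $f^-\mapsto f^+$ takes bounded subsets of $(C_c^\infty)^3$ to bounded subsets.

{\rm(ii)} This map is continuous for the $L^2$ topology on $(C_c^\infty)^3$.
\end{lemma}
{\bf Proof.} (i) We solve the semilinear hyperbolic system in $T=\chi_0+\chi_1+\chi_2$, starting from $q_j=f_j^-$ for $T<-3\rho$. Any two tubes intersect in the cube $[-\rho,\rho]^3$. So the support property is preserved, and the nonlinear terms vanish outside the cube.

It remains to bound the solution. Integrating $\partial_0|q_0|^2+\partial_1|q_1|^2=0$ over a backward quadrant with $\chi_2$ fixed, we find that $\int_{-\infty}^{\chi_0}|q_1|^2d\chi_0'$ is bounded in terms of $\rho$ and $\|f^-\|_{L^\infty}$. The same holds for $q_2$. The first equation and the Cauchy-Schwarz inequality now bound $q_0$. The other two equations are linear in $(q_1,q_2)$, so Gronwall's inequality bounds $q_1,q_2$, and then all derivatives.

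(ii) For a box $K=I_0\times I_1\times I_2$ let $\|q\|_K=\sum_j\big\|\sup_{\chi_j\in I_j}|q_j|\big\|_{L^2}$, the $L^2$ norm being taken over the other two intervals. By the Cauchy-Schwarz inequality,
$$\Big\|\int_{I_0}|q_1q_2|\,d\chi_0\Big\|_{L^2}\le\big\|\sup_{\chi_1}|q_1|\big\|_{L^2}\big\|\sup_{\chi_2}|q_2|\big\|_{L^2},$$
and similarly for the other products. Let $q$ be a fixed solution and $q+w$ another one. Then
$$\|w\|_K\le e_K+C(\|q\|_K+\|w\|_K)\|w\|_K,$$
where $e_K$ is the sum of the $L^2$ norms of the $w_j$ on the incoming faces of $K$. Partition $\R^3$ by a finite grid, depending only on $q$, so that $C\|q\|_K\le\frac14$ on every box. Unbounded boxes may be truncated beyond the supports of the data. If $e_K\le1/(16C)$, a continuity argument, in which $K$ is grown from its lowest corner, gives $\|w\|_K\le2e_K$. Induction over the boxes proves the claim. \hfill$\Box$

\medskip
The next lemma is a converse to the Loomis-Whitney bound. It rests on the classical lump solutions of Craik \cite{Cr} and Kaup \cite{Ka}.

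\begin{lemma}\label{lump}
Consider a transversal triad, a real number $\theta$, and numbers $n_j^\pm$ such that
\begin{equation}\label{MR}
n_0^--n_0^+=n_1^+-n_1^-=n_2^+-n_2^-=\theta,\qquad\min_{j,\pm}n_j^\pm>6\,\tau^{1/3}|\theta|^{2/3}.
\end{equation}
Then \eqref{3a} has a solution with envelopes $F_j^\pm\in C_c^\infty$ of actions $n_j^\pm$.
\end{lemma}
{\bf Proof.} By \eqref{env} we may work with \eqref{3q} and take $\tau=1$. Let $\gamma\in C_c^\infty(0,1)$ be real with $\int\gamma^2=1$. Put $\gamma_j=\gamma(\chi_j)$ and, for $\delta>0$,
$$Y=\delta+\int_{-\infty}^{\chi_0}\gamma^2+\int_{\chi_1}^\infty\gamma^2+\int_{\chi_2}^\infty\gamma^2,\qquad q_0=\frac{\gamma_1\gamma_2}Y,\quad q_1=\frac{\gamma_0\gamma_2}Y,\quad q_2=\frac{\gamma_0\gamma_1}Y.$$
This solves \eqref{3q}. Let $\Phi(\delta)=\int_{[0,1]^2}(\delta+s_1+s_2)^{-2}ds$. The action of $q_0$ falls from $\Phi(\delta)$ to $\Phi(\delta+1)$, and those of $q_1,q_2$ rise from $\Phi(\delta+1)$ to $\Phi(\delta)$. The transfer
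$$\theta=\Phi(\delta)-\Phi(\delta+1)=2\int_{[0,1]^3}(\delta+s_1+s_2+s_3)^{-3}ds\ge2(\delta+3)^{-3}$$
takes every positive value as $\delta$ varies, and $\Phi(\delta+1)\le9(\delta+3)^{-2}\le6\theta^{2/3}$. For $\theta<0$ use $-q(-\chi)$, and for $\theta=0$ the zero solution.

To supply the remaining action, add to $q_j$ a function independent of $\chi_j$, supported where the other two variables lie in $[2j+2,2j+3]$. These three tubes meet neither each other nor the previous ones. \hfill$\Box$

\section{Networks of wave packets}

A \emph{diagram} is a finite directed graph, without directed cycles or isolated vertices, with the following structure. Each vertex carries a triad and has six \emph{ports}, namely an entrance and an exit for each of its three frequencies. Each edge joins an exit to an entrance of the same frequency. A port is used by at most one edge, and the unused ports are called \emph{free}.

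A \emph{placement} assigns to each vertex $a$ a point $Z_a\in\R\times\R^2$, so that $Z_b-Z_a$ is a positive multiple of $V(\zeta)$ for every edge $a\to b$ of frequency $\zeta$. For a \emph{$\delta$-placement} we require only that it be a positive multiple of some $(1,w)$ with $|w-v(\zeta)|<\delta$.

Starting at a free entrance and keeping the same frequency through successive vertices, we arrive at a free exit. Such a path is a \emph{track}. In a placement, each track lies on a straight line, with which we identify it. The placement is \emph{clean} if two different tracks meet only at a vertex belonging to both.

\begin{definition}
A \emph{network} is a diagram which has a $\delta$-placement for every $\delta>0$, together with an action at every port. The actions agree at the two ends of each edge, and satisfy \eqref{MR} at each vertex $a$ for some transfer $\theta_a$.

A \emph{circuit} is a diagram with transversal triads, together with an envelope in $C_c^\infty$ at every port. The envelopes agree at the two ends of each edge, and at each vertex they are the incoming and outgoing envelopes of a solution of \eqref{3a}.
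\end{definition}

A network may have vertices with $\tau=0$. There the inequality in \eqref{MR} says only that the actions are positive.

From now on $r\in[1,\infty)$ is fixed. The \emph{cost} of a port with frequency $\zeta$ and action $n$ is $p(\zeta)(1+|\zeta|^2)^rn$. The cascade takes place in the sector of regular frequencies
$$\Sigma=\{[\xi,\eta]:\ \xi>-\eta>0\}.$$
The theorems will follow from three propositions.

\begin{proposition}[Geometric optics]\label{P1}
Given a circuit with a clean placement, there are solutions $u_\kappa$ of \eqref{ZK} with data in $C_c^\infty$, and times $t_\kappa>0$, such that as $\kappa\to0$
$$\int m|\hat u_\kappa(0)|^2d\zeta\to2\!\!\sum_{\text{free entrances}}\!\!m(\zeta)p(\zeta)n,\qquad\int m|\hat u_\kappa(t_\kappa)|^2d\zeta\to2\!\!\sum_{\text{free exits}}\!\!m(\zeta)p(\zeta)n.$$
Here $\zeta$ and $n$ are the frequency and action of the port. The weight $m$ is any even continuous function, of polynomial growth in the first limit and bounded in the second.
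\end{proposition}

\begin{proposition}[Cascade]\label{P2}
Let $\zeta_*\in\Sigma$, $n_*>0$, $R\ge1$ and $0<\eps<1$. There is a network with the following properties. Some of its free entrances have a common frequency within $\eps$ of $\zeta_*$ and total action $n_*$. The other free entrances have total cost less than $\eps$. The free exits satisfy
$$\sum_{|\zeta|>R}\omega(\zeta)n\ge(1-\eps)\omega(\zeta_*)n_*,\qquad\sum_{|\zeta|<1/R}p(\zeta)n\ge(1-\eps)p(\zeta_*)n_*.$$
\end{proposition}

\begin{proposition}[Realization]\label{P3}
For every network and $\eps>0$ there is a circuit with a clean placement such that the following holds. The free entrances and exits of the network correspond to distinct free entrances and exits of the circuit, with frequencies and actions changed by less than $\eps$. The remaining free entrances of the circuit have total cost less than $\eps$.
\end{proposition}

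\noindent{\bf Proof of Theorem \ref{dual}.} Fix $\zeta_*\in\Sigma$ with $|\zeta_*|=1$, so that $\omega(\zeta_*)=p(\zeta_*)$. Define $n_*$ by $2p(\zeta_*)n_*=\mu^2$. Apply Proposition \ref{P2} and then Proposition \ref{P3}, with sufficiently small tolerances, and apply Proposition \ref{P1} to the resulting circuit.

At time zero take $m=|\zeta|^{2s}$ with $s=0,1,r$. At time $t_\kappa$ first take a bounded weight $0\le m\le|\zeta|^21_{\{|\zeta|>R\}}$, and then a weight $0\le m\le1_{\{|\zeta|<1/R\}}$, in each case with equality on the right at the finitely many exit frequencies. The initial limits are as close to $\mu^2$ as we wish, and the final limits are at least $\mu^2$ up to an arbitrarily small error. It remains to take $\kappa$ small. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} We use Hani's Baire category argument \cite{Hani}, with decoupling by translation as in \cite{Chen2}. For real $s\in(1,r]$ and $K\in\mathbb N$, the set
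$$\mathcal A_{s,K}=\Big\{u_0\in H^r:\ \sup_{t>0}\|u(t)\|_{H^s}>K\Big\}$$
is open. We show that it is dense.

Let $u$ be a solution with $u_0\in C_c^\infty$, and let $r'\ge1$ be finite. Apply Theorem \ref{dual} with exponent $r'$, with $\mu$ small, $\eps=\mu/2$ and $R^{s-1}\mu>2K$. This gives a solution $w$ with $w(0)\in C_c^\infty$ as small as we wish in $H^{r'}$, and $\|w(t_0)\|_{H^s}>K$.

Let $w_y=w(t,x-y)$, and let $U_y$ be the solution with datum $u_0+w_y(0)$. The sum $u+w_y$ solves \eqref{ZK} up to the error $2\partial_{x_1}(uw_y)$. By dominated convergence, this error tends to zero in $L^1([0,t_0];L^2)$ as $|y|\to\infty$. Lemma \ref{stab} then shows that $U_y(t_0,\cdot+y)$ converges weakly in $L^2$ to $w(t_0)$. By lower semicontinuity, $\|U_y(t_0)\|_{H^s}>K$ for large $|y|$. Hence $\mathcal A_{s,K}$ is dense, also when $r=\infty$.

Finally, intersect the sets $\mathcal A_{s,K}$ over $K$ and over a sequence $s\downarrow1$. Since solutions are bounded in $H^s$ on bounded time intervals, this dense $G_\delta$ set has the stated property. \hfill$\Box$

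\section{Geometric optics}

In this section we prove Proposition \ref{P1}. The argument is standard resonant geometric optics \cite{R}: the resonant quadratic terms give \eqref{3a}, and a correction term removes the others.

A dilation of a clean placement is clean. We dilate until all vertices, and all pairs of tracks without a common vertex, are far apart compared with the sizes of the envelopes and interaction regions. For each track $\ell$ define an amplitude $a_\ell(T,X)$, supported near $\ell$, as follows. Near a vertex $b$ of $\ell$, it is the relevant component of the solution of \eqref{3a}, translated by $Z_b$. Elsewhere it is the freely transported envelope. These definitions agree because the envelopes agree along edges.

Near any point of space-time, either at most one amplitude is present and it is freely transported, or the amplitudes present belong to one vertex and solve \eqref{3a}. After a translation, all interactions occur in $0<T<T_1$.

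Let $\zeta_\ell$ be the frequency of $\ell$, and put
$$b_\ell=-i\sqrt{p(\zeta_\ell)}\,a_\ell,\qquad\varphi_\ell=\zeta_\ell\cdot x+\omega(\zeta_\ell)t.$$
Introduce also indices $-\ell$, with $\zeta_{-\ell}=-\zeta_\ell$, $\varphi_{-\ell}=-\varphi_\ell$ and $b_{-\ell}=\bar b_\ell$. Summing over signed indices and evaluating the amplitudes at $(\kappa t,\kappa x)$, define the real function
$$\tilde u=\kappa\sum_\ell b_\ell e^{i\varphi_\ell}+\kappa^2\sum_{\Omega(\zeta_\ell,\zeta_{\ell'})\ne0}\frac{p(\zeta_\ell+\zeta_{\ell'})}{\Omega(\zeta_\ell,\zeta_{\ell'})}\,b_\ell b_{\ell'}e^{i(\varphi_\ell+\varphi_{\ell'})}.$$
The operator $\partial_t+\partial_{x_1}\Delta$ multiplies $e^{i(\varphi_\ell+\varphi_{\ell'})}$ by $-i\Omega(\zeta_\ell,\zeta_{\ell'})$. Hence $\partial_t\tilde u+\partial_{x_1}(\Delta\tilde u+\tilde u^2)$ equals
$$\kappa^2\sum_\ell e^{i\varphi_\ell}(\partial_T+v(\zeta_\ell)\cdot\nabla_X)b_\ell+i\kappa^2\sum_{\Omega(\zeta_\ell,\zeta_{\ell'})=0}p(\zeta_\ell+\zeta_{\ell'})b_\ell b_{\ell'}e^{i(\varphi_\ell+\varphi_{\ell'})}+O(\kappa^3).$$
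The terms with $\ell'=-\ell$ vanish because $p(0)=0$. By Lemma \ref{triad}(i), the other nonzero terms of the second sum come from the relation $\zeta_0=\zeta_1+\zeta_2$ at some vertex. By \eqref{3a} they cancel the first sum.

So for $0\le t\le t_\kappa:=T_1/\kappa$ the error is $O(\kappa^3)$ and is supported in a set of area $O(\kappa^{-2})$. Its $L^2$ norm is $O(\kappa^2)$, while $\|\partial_{x_1}\tilde u\|_{L^\infty}\lesssim\kappa$. Let $u_\kappa$ be the solution with datum $\tilde u(0)$. Lemma \ref{stab} gives $\|u_\kappa(t_\kappa)-\tilde u(t_\kappa)\|\lesssim\kappa$.

The correction term is $O(\kappa)$ in every $H^s$. The Fourier transform of $\kappa b_\ell e^{i\varphi_\ell}$ concentrates at $\zeta_\ell$, with rapidly decaying tails, and has squared norm $|p(\zeta_\ell)|\|a_\ell\|^2$. At $T=0$ and $T=T_1$ the amplitudes of different tracks have disjoint supports, and are translates of the envelopes at the free entrances and free exits respectively. Both limits follow. \hfill$\Box$

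\section{The cascade}

We now prove Proposition \ref{P2}. First we show that every frequency in $\Sigma$ belongs to a triad with collinear velocities.

\begin{lemma}\label{deg}
For $B\in\Sigma$ there is a triad $(Q;B,P)$ such that
$$v(Q)=v(B)+\alpha e,\qquad v(P)=v(B)-\beta e,\qquad e=(1,-\lambda),$$
where $\alpha,\beta,\lambda$ are positive and continuous in $B$.
\end{lemma}
{\bf Proof.} For $0<X<1$ define $b\in(0,1)$ by $b^3=X^2(1-X^2)/(9-X^2)$, and set
$$Q=[1,b],\qquad B=\Big[\frac{1+X}2,\,-\frac{b(3-X)}{2X}\Big],\qquad P=\Big[\frac{1-X}2,\,\frac{b(3+X)}{2X}\Big].$$
Then $Q=B+P$, and the choice of $b$ gives $\Omega(B,P)=0$. A direct computation yields
$$v(Q)-v(B)=\frac{(1-X)(3+X)}4\Big(1,-\frac{3b^2}{X^2}\Big),\qquad v(B)-v(P)=X\Big(1,-\frac{3b^2}{X^2}\Big).$$
The slopes of $B$ and $P$ satisfy
$$\Big(-\frac{\eta_B}{\xi_B}\Big)^3=\frac{(1-X)(3-X)^2}{X(3+X)(1+X)^2},\qquad\Big(\frac{\eta_P}{\xi_P}\Big)^3=\frac{(1+X)(3+X)^2}{X(3-X)(1-X)^2}>1.$$
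The first expression decreases strictly from $\infty$ to $0$. So every direction in $\Sigma$ is that of $B$ for exactly one $X$. For this $X$ the three frequencies are regular and non-parallel. A dilation finishes the proof. \hfill$\Box$

\medskip
For an integer $N\ge2$ define the space-time vectors
$$\mathbf q=N\beta\,V(Q),\qquad\mathbf p=(N-1)\alpha\,V(P),\qquad\mathbf g=\mathbf q+\mathbf p.$$
Lemma \ref{deg} gives
\begin{equation}\label{close}
N\mathbf g-\mathbf q=N(N-1)(\alpha+\beta)V(B).
\end{equation}
Moreover $\mathbf g$ is a positive multiple of $(1,v_N)$, where
$$v_N=v(B)+\gamma_Ne,\qquad\gamma_N=\frac{\alpha\beta}{N\beta+(N-1)\alpha}.$$
This will be the mean velocity of a glider.

\begin{lemma}\label{align}
Let $\mathcal K\subset\Sigma$ be compact. For all large $N$ and all $B\in\mathcal K$ there is a triad $(A;B,k)$ with $p(k)\sim|k|\sim N^{-1}$, and a positive multiple $\mathbf k$ of $V(k)$, such that
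\begin{equation}\label{plane}
N\mathbf g+\mathbf k\ \text{ is a positive multiple of }V(A).
\end{equation}
\end{lemma}
{\bf Proof.} Let $B=[\xi,\eta]$, $k=k(B,\sigma)$ and $A=B+k$, with $\sigma>0$ small. By \eqref{exp} and Lemma \ref{nb}, $p(k)\sim|k|\sim\sigma$ and $(A;B,k)$ is a triad. Also
$$\det\big(v(A)-v(k),\,v_N-v(k)\big)=-2\xi\eta(\xi^3+\eta^3)\,\sigma-(\lambda\xi^2+\eta^2)\,\gamma_N+O(\sigma^2+\sigma\gamma_N).$$
The coefficient of $\sigma$ is positive on $\Sigma$. So for large $N$ the determinant vanishes at some $\sigma\sim\gamma_N\sim N^{-1}$. The first coordinates of $v(k)$, $v(A)$ and $v_N$ are
$$O(\sigma^2),\qquad\xi^2-2\xi\eta^2\sigma+O(\sigma^2),\qquad\xi^2+\gamma_N.$$
Hence $v(A)$ lies strictly between $v(k)$ and $v_N$, which gives \eqref{plane}. \hfill$\Box$

\medskip
The next lemma converts almost all of the wave $A$ into $B$ and $k$, however small its action is.

\begin{lemma}\label{step}
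Fix $N,A,B,k$ as in Lemma \ref{align}, and let $n>0$ and $0<\delta<1$. For all large integers $J$ there is a network with
\begin{itemize}
\item[\rm(i)] $J$ free entrances of frequency $A$, each of action $n/J$;
\item[\rm(ii)] $J^2$ free exits of frequency $B$, each of action $(1-\delta)n/J^2$;
\item[\rm(iii)] free exits of frequency $k$ with total action at least $(1-\delta)n$.
\end{itemize}
Its other free entrances have total cost $O(J^{-1/4})$ as $J\to\infty$.
\end{lemma}
{\bf Proof.} Put
$$\nu=J^{-5/4},\qquad\nu_0=J^{-3},\qquad\theta=(1-\delta)nJ^{-2}-\nu_0.$$

{\bf Step 1} (One glider). For $0\le i\le N(J+1)$ place a vertex $\mathsf M_i$ at $i\mathbf g$ and a vertex $\mathsf S_i$ at $i\mathbf g+\mathbf q$, both with the triad $(Q;B,P)$. Whenever both ends exist, draw the edges
$$\mathsf M_i\xrightarrow{\ Q\ }\mathsf S_i,\qquad\mathsf S_i\xrightarrow{\ P\ }\mathsf M_{i+1},\qquad\mathsf S_i\xrightarrow{\ B\ }\mathsf M_{i+N}.$$
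By \eqref{close} this is a placement. The actions of $(Q,B,P)$ at the entrances and exits are
$$\mathsf M_i:\ (\nu_0,\nu,\nu)\mapsto(\nu,\nu_0,\nu_0),\qquad\mathsf S_i:\ (\nu,\nu_0,\nu_0)\mapsto(\nu_0,\nu,\nu).$$
Every edge has action $\nu$, and \eqref{MR} holds because $\tau=0$. Exactly $N+1$ free entrances have action $\nu$, namely $P$ at $\mathsf M_0$ and $B$ at $\mathsf M_0,\dots,\mathsf M_{N-1}$. The other $O(J)$ free entrances have action $\nu_0$.

{\bf Step 2} (Exchanges). Take $2J$ copies of the glider, the $l$-th being translated by $l\mathbf k$. For $1\le i,j\le J$, insert a vertex $\mathsf E_{i,j}$ with triad $(A;B,k)$ at the midpoint of the edge $\mathsf S_{jN}\to\mathsf M_{(j+1)N}$ of glider number $i+j$. Up to a common translation, the position of $\mathsf E_{i,j}$ is
$$(i+j)\mathbf k+jN\mathbf g=i\mathbf k+j(N\mathbf g+\mathbf k).$$
By \eqref{plane} we still have a placement after adding the edges
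$$\mathsf E_{i,j}\xrightarrow{\ A\ }\mathsf E_{i,j+1},\qquad\mathsf E_{i,j}\xrightarrow{\ k\ }\mathsf E_{i+1,j}.$$

Give every $\mathsf E_{i,j}$ the transfer $\theta$. Each of the $J$ tracks of frequency $A$ starts with action $n/J$, and ends with action at least $\delta n/J$. Each of the $J$ tracks of frequency $k$ starts with action $\nu$ and ends with $\nu+J\theta$. The wave $B$ enters $\mathsf E_{i,j}$ with action $\nu$ and leaves with $\nu+\theta$. At the following vertex $\mathsf M_{(j+1)N}$ we raise both actions of $B$ by $\theta$. Its exit of frequency $B$ is free, and now has action $\nu_0+\theta=(1-\delta)n/J^2$.

{\bf Step 3} (Verification). For large $J$, all six actions at $\mathsf E_{i,j}$ are at least $J^{-5/4}$, whereas $6\tau^{1/3}\theta^{2/3}=O(J^{-4/3})$. So \eqref{MR} holds, and we have a network satisfying (i) and (ii). The exits of frequency $k$ carry the action $J\nu+J^2\theta\ge(1-\delta)n$. The free entrances not listed in (i) have frequencies in $\{Q,B,P,k\}$ and total action $O(J\nu+J^2\nu_0)=O(J^{-1/4})$. \hfill$\Box$

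\medskip
\noindent{\bf Proof of Proposition \ref{P2}.} Since $\omega=4p(p^2-3\xi\eta)$, the pair $(p,\omega)$ is a coordinate system on $\Sigma$, with range $\{0<4p^3<\omega\}$. Let $(p_*,\omega_*)$ be the coordinates of $\zeta_*$. Choose $B_0\in\Sigma$ with $\omega(B_0)=\omega_*$, and with $p(B_0)<\eps p_*/2$ so small that $|B_0|^2=\omega_*/p(B_0)>R^2$. Let $\mathcal K\subset\Sigma$ be a compact neighbourhood of the arc $\{p(B_0)\le p\le p_*,\ \omega=\omega_*\}$.

For large $N$, Lemma \ref{align} defines successive triads $(B_{l+1};B_l,k_l)$ as long as $B_l\in\mathcal K$. Each step raises $p$ by $p(k_l)\sim N^{-1}$ and changes $\omega$ by $\omega(k_l)=O(N^{-3})$. So the sequence stays in $\mathcal K$ up to the first index $L$ with $p(B_L)\ge p_*$, we have $L\lesssim N$, and $B_L\to\zeta_*$ as $N\to\infty$. Fix $N$ so large that $|B_L-\zeta_*|<\eps$ and all $|k_l|<1/R$. Then choose $\delta$ with $(1-\delta)^L\ge1-\eps/2$.

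For $i=0,\dots,L-1$, apply Lemma \ref{step} with $A=B_{L-i}$, $B=B_{L-i-1}$, $n=(1-\delta)^in_*$, and with $J^{2^i}$ in place of $J$. The exits (ii) of each network match the entrances (i) of the next in number, frequency and action. Join them by edges. If at each junction we translate all later networks by a large multiple of the relevant $V(B)$, the directions of the new edges become as close to $V(B)$ as we wish. So the union is a network.

For large $J$ its auxiliary entrances cost less than $\eps$. The free exits of frequency $B_0$ carry an action of at least $(1-\eps/2)n_*$, and so do the exits (iii) of each stage. Since $\omega(B_0)=\omega_*$ and $\sum_lp(k_l)\ge(1-\eps/2)p_*$, the proposition follows. \hfill$\Box$

\section{Realization of networks}

It remains to prove Proposition \ref{P3}. Each edge of the network will be replaced by a sequence of interactions with long waves.

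\subsection{Mirrors}

A strong wave $q_2$ concentrated near the plane $\chi_0+\chi_1=0$ exchanges $q_0$ and $q_1$. Write $\check f(y_1,y_2)=f(-y_1,y_2)$.

\begin{lemma}\label{thin}
Let $\mathcal B\subset C_c^\infty$ be bounded and $\eps>0$. There is $f_2\in C_c^\infty$ such that, for every $f\in\mathcal B$, the incoming data $(f,0,f_2)$ for \eqref{3q} give $\|f_1^+-\check f\|<\eps$, and the incoming data $(0,f,-f_2)$ give $\|f_0^+-\check f\|<\eps$.
\end{lemma}
{\bf Proof.} Let the elements of $\mathcal B$ be supported in $[-\rho,\rho]^2$. Take $\psi\in C_c^\infty(-\rho-2,\rho+2)$ equal to $1$ on $[-\rho-1,\rho+1]$. Let $\Theta(s)=\Theta_0(s/\delta)$, where $0<\delta<1$ and $\Theta_0$ is smooth, equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$. With $s=\chi_0+\chi_1$ put $f_2=\Theta'(s)\psi(\chi_1)$.

On the cube $[-\rho-3,\rho+3]^3$ we compare the solution with data $(f,0,f_2)$ to
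$$q_0^*=\cos\Theta(s)\,f(\chi_1,\chi_2),\qquad q_1^*=\sin\Theta(s)\,f(-\chi_0,\chi_2),\qquad q_2^*=f_2.$$
The two have the same incoming data. Outside the strip $0\le s\le\delta$, $q^*$ solves \eqref{3q}. Inside the strip $f(\chi_1,\chi_2)-f(-\chi_0,\chi_2)=O(\delta)$, so the three equations hold up to errors $O(1)$.

Let $h(s)=1+2\delta/(\delta^2+s^2)$. Then $|f_2|\lesssim h$, and the errors are $O(\delta h)$. Put $w=q-q^*$ and $m=\max(|w_0|,|w_1|,|w_2|/h)$. As long as $m\le1$,
$$|\partial_jw_j|\le Ch\,(m+\delta),\qquad j=0,1,2,$$
with $C$ independent of $\delta$ and $f$. The function
$$\phi=\int_{-2\rho-6}^sh+\chi_2+\rho+3$$
is nonnegative and bounded on the cube, uniformly in $\delta$. It satisfies $\partial_0\phi=\partial_1\phi=h$ and $\partial_2\phi=1$, and $h$ does not depend on $\chi_2$.

Suppose that $m\le1$ on the part of the cube where $T\le T_0$, and let $m_*$ be the supremum of $e^{-2C\phi}m$ there. Integration along the characteristics gives $m_*\le\frac12(m_*+\delta)$, so $m_*\le\delta$. By continuity in $T_0$, for small $\delta$ we get $m\lesssim\delta$ on the whole cube. Thus $\|f_1^+-\check f\|\lesssim\delta$.

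For the second assertion, argue in the same way with $q_0^*=\sin\Theta\,f(-\chi_1,\chi_2)$, $q_1^*=\cos\Theta\,f(\chi_0,\chi_2)$ and $q_2^*=-f_2$. \hfill$\Box$

\medskip
Let $\zeta,\zeta'$ be neighbours with pump frequency $k$. A \emph{mirror} from $\zeta$ to $\zeta'$ is a vertex with this triad, with the zero envelope at the entrance $\zeta'$ and a chosen envelope, the \emph{pump}, at the entrance $k$. Its input is the envelope at the entrance $\zeta$, and its output is the envelope at the exit $\zeta'$. A \emph{chain} is a finite sequence of mirrors, the output of each being the input of the next. Its cost is the total cost of the pumps. A chain $\zeta\to\zeta'\to\zeta$ is an \emph{excursion}.

For a basis $(e_1,e_2)$ of $\R^2$ we write
$$[F]_{e_1,e_2}(y)=|\det(e_1,e_2)|^{1/2}F(y_1e_1+y_2e_2).$$
Let $\mathcal O$ be the group of unitary operators
$$Uf(y)=e^{i\vartheta(y_1)}h'(y_1)^{1/2}f(h(y_1),y_2),$$
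where $h$ is an increasing diffeomorphism of $\R$ and $\vartheta$ is smooth and real.

\begin{lemma}\label{mirror}
Let $\zeta_*$ be regular, $\mathcal B\subset C_c^\infty$ bounded and $\eps>0$. There are a neighbourhood $\mathcal W$ of $\zeta_*$ and a bounded set $\mathcal B'\subset C_c^\infty$ such that the following holds for all neighbours $\zeta,\zeta'\in\mathcal W$ with pump frequency $k$.
\begin{itemize}
\item[\rm(i)] Let $e$ be any nonzero multiple of $v(\zeta')-v(\zeta)$, and let $\lambda>0$ and $U\in\mathcal O$. If $f=[F]_{e,\,v(k)-v(\zeta)}$ belongs to $\mathcal B$, there is a mirror of cost less than $\eps$ which turns $F$ into $F'$, where
$$[F']_{\lambda e,\,v(k)-v(\zeta')}=Uf',\qquad f'\in\mathcal B',\qquad\|f'-f\|<\eps.$$
\item[\rm(ii)] If $F\in\mathcal B$, there is a mirror of cost less than $\eps$ which turns $F$ into some $F'\in\mathcal B'$ with $\|F'-F\|<\eps$.
\end{itemize}
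\end{lemma}
{\bf Proof.} (i) Suppose first that $e=v(\zeta')-v(\zeta)$, $\lambda=1$ and $U=I$. By \eqref{env}, the incoming and outgoing data for \eqref{3q} are $\tau^{-1/2}f$ and $\tau^{-1/2}[F']_{-e,\,v(k)-v(\zeta')}$. Since $\tau\sim1$, the former ranges over a bounded set. Lemmas \ref{thin} and \ref{scat}(i) give the conclusion with one fixed $f_2$. The cost of the pump is $O(p(k)\|f_2\|^2)$, which tends to zero as $\mathcal W$ shrinks.

For the general case, let $h_j(\chi_j)$ be increasing diffeomorphisms and $\vartheta_j(\chi_j)$ smooth real functions, $j=0,1$. Put $H=(h_0,h_1,\chi_2)$. If $q$ solves \eqref{3q}, so does
$$\big(e^{i\vartheta_1}(h_1')^{1/2}\,q_0\circ H,\quad e^{i\vartheta_0}(h_0')^{1/2}\,q_1\circ H,\quad e^{i(\vartheta_1-\vartheta_0)}(h_0'h_1')^{1/2}\,q_2\circ H\big).$$
This symmetry acts on the input and on the output by two independent elements of $\mathcal O$, and preserves the norm of the pump. As $\mathcal O$ contains the dilations of $y_1$, we obtain (i) for positive multiples $e$. For negative multiples, replace $\mathcal B$ by its reflection in $y_1$.

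(ii) Apply (i), for a larger bounded set and a smaller tolerance, with $|e|=1$, $\lambda=1$ and $U=I$. By \eqref{exp} the two bases stay in a compact set of bases, and their difference tends to zero as $\mathcal W$ shrinks. \hfill$\Box$

\subsection{Reshaping}

One mirror acts on only one variable. Nevertheless, chains can produce any shape.

\begin{lemma}\label{shape}
Let $\zeta$ be regular, $\eps>0$, and let $F,G\in C_c^\infty$ satisfy $\|F\|=\|G\|>0$. There is a chain from $\zeta$ to $\zeta$, of cost less than $\eps$, which turns $F$ into some $F'$ with $\|F'-G\|<\eps$.
\end{lemma}
{\bf Proof.} For $k=k(\zeta,\sigma)$ put
$$e_1^\sigma=\sigma^{-1}\big(v(\zeta+k)-v(\zeta)\big),\qquad e_2^\sigma=v(k)-v(\zeta).$$
As $\sigma\to0$ these vectors tend to the basis $(d,-v(\zeta))$, and we identify envelopes with their expressions in this basis. Let $\mathcal G_+$ be the set of unitary operators $U$ on $L^2$ such that each $f\in C_c^\infty$ can be sent arbitrarily close to $Uf$ by chains of arbitrarily small cost. A second chain may be adapted to the exact output of a first one, so $\mathcal G_+$ is closed under products. Hence $\mathcal G=\{U:U,U^{-1}\in\mathcal G_+\}$ is a group. It is closed in the unitary group for the strong topology.

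{\bf Step 1} (Generators). Two applications of Lemma \ref{mirror}(i) give the following, for any bounded $\mathcal B$ and all small $\sigma\ne0$. An excursion through $\zeta+k$ turns an envelope with expression $f\in\mathcal B$ in the basis $(\lambda e_1^\sigma,e_2^\sigma)$ into one with expression $Uf'$ in the basis $(\lambda'e_1^\sigma,e_2^\sigma)$. The cost and $\|f'-f\|$ are below a prescribed tolerance, and $f'$ stays in a bounded set. This is uniform in $\lambda,\lambda'>0$ and $U\in\mathcal O$. In particular $\mathcal O\subset\mathcal G$.

For each small $\sigma>0$, Lemma \ref{nb}(ii) provides $\sigma'\in(0,\sigma)$ such that
$$e_1^{\sigma'}=c_1(e_1^\sigma+\alpha e_2^\sigma),\qquad e_2^{\sigma'}=c_2(e_2^\sigma+\beta e_1^\sigma),\qquad\alpha\beta\ne0.$$
Here $c_1,c_2\to1$ and $\alpha,\beta\to0$ as $\sigma\to0$. The matrix of $(\lambda e_1^{\sigma'},e_2^{\sigma'})$ in the basis $(\lambda e_1^\sigma,e_2^\sigma)$ is
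$$S_\sigma=\begin{pmatrix}c_1&c_2\beta/\lambda\\c_1\lambda\alpha&c_2\end{pmatrix}.$$
Take $\lambda=1/|\alpha|$ or $\lambda=|\beta|$. Along a sequence $\sigma\to0$, the matrix $S_\sigma$ tends respectively to
$$S=\begin{pmatrix}1&0\\\pm1&1\end{pmatrix}\qquad\text{or}\qquad S=\begin{pmatrix}1&\pm1\\0&1\end{pmatrix}.$$

Fix $U\in\mathcal O$ and make three excursions. The first, with parameter $\sigma$, passes from the basis $(e_1^\sigma,e_2^\sigma)$ to $(\lambda e_1^\sigma,e_2^\sigma)$. The second, with parameter $\sigma'$, applies $U$ in the basis $(\lambda e_1^{\sigma'},e_2^{\sigma'})$. The third, with parameter $\sigma$, returns from $(\lambda e_1^\sigma,e_2^\sigma)$ to $(e_1^\sigma,e_2^\sigma)$. Since $S_\sigma\to S$, for a given input and tolerance the expressions of all three inputs lie in bounded sets independent of $\sigma$. Write $\Psi^*f=|\det D\Psi|^{1/2}f\circ\Psi$. Letting $\sigma\to0$, we conclude that $(S^*)^{-1}US^*\in\mathcal G_+$. The same holds for $U^{-1}$, so this operator belongs to $\mathcal G$, for both limits $S$.

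{\bf Step 2} (Shears). The diffeomorphisms $\Psi$ with $\Psi^*\in\mathcal G$ form a group. It contains every $H(y)=(h(y_1),y_2)$ with $h$ increasing, and hence $H^{-1}SHS^{-1}$. For the lower triangular $S$ this map is
$$y\mapsto\big(y_1,\ y_2\pm(h(y_1)-y_1)\big).$$
By composition we obtain every vertical shear $(y_1,y_2+\phi(y_1))$ with $\phi$ smooth and $\phi'$ bounded. For the upper triangular $S$ and $h(y_1)=2y_1$ we obtain $(y_1\mp y_2/2,\,y_2)$. Conjugation by dilations of $y_1$ and inversion give all linear horizontal shears. So the group contains $SL_2(\R)$, and therefore also the nonlinear horizontal shears.

By taking strong limits, $\mathcal G$ contains the horizontal and vertical shears by step functions. It also contains the operators of the form used in $\mathcal O$ with $h$ piecewise linear and $\vartheta$ a step function.

{\bf Step 3} (Transitivity). Let $f$ vanish outside a square, and be a nonzero constant on each cell of a uniform grid in that square. A horizontal shear moves the cells into distinct consecutive columns, and a vertical shear then puts them in one row. A piecewise linear $h$ and a step function $\vartheta$ turn the result into the indicator function of a rectangle. A translation and an element of $SL_2(\R)$ turn that into the indicator function of $[0,\|f\|]^2$.

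Thus any two such functions with the same norm lie in one orbit of $\mathcal G$. They are dense in each sphere of $L^2$. So there is $U\in\mathcal G$ with $\|UF-G\|<\eps/2$, and the lemma follows. \hfill$\Box$

\subsection{Construction of the circuit}

Fix a network. There is $c>0$ such that the inequalities in \eqref{MR} remain true when all actions are decreased by $2c$. Let $\delta>0$ be small. Fix $F_0\in C_c^\infty$ of norm one. Let $\mathcal B$ consist of the multiples of $F_0$ whose action exceeds the largest action of the network by at most one.

Let $\zeta$ be the frequency of an edge. By repeated use of Lemma \ref{mirror}(ii), it has a neighbourhood $\mathcal W_\zeta$ with the following property. Along any path of $32$ steps between neighbours in $\mathcal W_\zeta$, each element of $\mathcal B$ can be transported by a chain with cost and $L^2$ error less than $\delta$. Let $\mathcal U_\zeta$ be given by Lemma \ref{nb}(iii). Since $v$ is a local diffeomorphism at $\zeta$, we can fix three points of $\mathcal U_\zeta$ whose velocities form a triangle with $v(\zeta)$ in its interior.

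By Lemma \ref{triad}(ii), we replace the triad of each vertex by a nearby transversal triad. We require that frequencies move by less than $\eps$, that both ends of each edge stay in the corresponding $\mathcal U_\zeta$, and that the inequalities in \eqref{MR} still hold with the actions decreased by $c$. The ends of an edge now have frequencies $\zeta',\zeta''\in\mathcal U_\zeta$. Join them by the path of $32$ steps that goes from $\zeta'$ to $\zeta$, then to each of the three chosen points and back, and finally to $\zeta''$.

We define the envelopes by going through the vertices in an order compatible with the edges. Suppose that we have reached $b$. For each edge $a\to b$, the envelope $F$ at the exit of $a$ is known. We insert a chain from Lemma \ref{shape} which sends $F$ close to $\|F\|F_0$, followed by the chain that transports $\|F\|F_0$ along the chosen path. If the first chain is accurate enough, Lemma \ref{scat}(ii) shows that the output $F'$ satisfies
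$$\big|\,\|F'\|-\|F\|\,\big|<2\delta.$$

As the incoming actions at $b$ we take these numbers $\|F'\|^2$, together with the prescribed actions at the free entrances. By induction they differ from those of the network by $O(\delta)$. So Lemma \ref{lump} applies with the original transfer $\theta_b$, and provides incoming envelopes $G_j$ with exactly these actions. At a free entrance we put $G_j$ itself. At any other entrance we insert one more chain from Lemma \ref{shape}, which sends $F'$ close to $G_j$. By Lemma \ref{scat}(ii), we can make the outgoing actions differ by less than $\delta$ from those given by Lemma \ref{lump}. This completes the induction step.

The errors in the actions merely add up along the tracks of the network. The constants in $O(\delta)$ therefore depend only on the network, and not on the perturbed triads. Each inserted chain can be taken of cost less than $\delta$. For small $\delta$ we obtain a circuit $\mathcal C$ with all the properties in Proposition \ref{P3}, except for the placement. Note that two vertices of $\mathcal C$ are joined by at most one edge.

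\subsection{Clean placement}

Insert two excursions into every edge of $\mathcal C$, using Lemma \ref{mirror}(ii). We do this in an order compatible with the edges, adapting each excursion to the envelope that actually arrives. By Lemma \ref{scat}(ii), the changes of the old envelopes and the added cost can be made arbitrarily small.

Each excursion brings two \emph{new} vertices and two \emph{new} velocities, namely those of the neighbour and of the pump. By Lemma \ref{nb}(ii), we take them in general position with respect to all velocities already present. Then:
\begin{itemize}
\item[(a)] each new direction occurs only at the two vertices of its excursion;
\item[(b)] three distinct directions, at least one of which is new, span $\R^3$.
\end{itemize}
Each edge of $\mathcal C$ has become a path of five edges, which we call a \emph{link}. By (b), the directions of the edges of a link span $\R^3$.

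The resulting circuit has a placement. Indeed, each edge of the network, of frequency $\zeta$, has been replaced by a path whose velocities have $v(\zeta)$ in the interior of their convex hull. So for $w$ near $v(\zeta)$, the vector $(1,w)$ is a combination, with strictly positive coefficients, of the directions of all edges of that path. Hence a $\delta'$-placement of the network with $\delta'$ small extends to a placement of the circuit.

Let $\mathcal V$ be the vector space of all families $(Z_a)$ such that $Z_b-Z_a\in\R V(\zeta)$ for each edge $a\to b$ of frequency $\zeta$. The placements form a nonempty open subset of $\mathcal V$. Two tracks with a common vertex have different directions, and so meet only there. Let $\ell,\ell'$ be tracks without a common vertex, with directions $W,W'$, and put $\Pi=\operatorname{span}(W,W')$. For any vertices $a\in\ell$ and $a'\in\ell'$, the two lines meet if and only if
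\begin{equation}\label{meet}
Z_{a'}-Z_a\in\Pi.
\end{equation}
This condition defines a subspace of $\mathcal V$. An open set is not covered by finitely many proper subspaces, so it suffices to show that this subspace is proper.

Suppose instead that \eqref{meet} holds on all of $\mathcal V$. Choose links $\Lambda\ni a$ and $\Lambda'\ni a'$. Since the directions of each link span $\R^3$, any choice of positions on $\Lambda\cup\Lambda'$ compatible with the edges of these two links extends to an element of $\mathcal V$.

\medskip
\noindent{\bf Case 1}\hspace{2mm} $\Lambda$ and $\Lambda'$ have no common vertex.

We can translate one link arbitrarily while fixing the other. This contradicts \eqref{meet}.

\medskip
\noindent{\bf Case 2}\hspace{2mm} $\Lambda$ and $\Lambda'$ coincide or share an endpoint.

Then $\Lambda\cup\Lambda'$ is a path, disregarding orientations. Replace $a\in\ell$ and $a'\in\ell'$ by a closest such pair on this path. The lengths of the edges between them are arbitrary, so by \eqref{meet} all their directions lie in $\Pi$. By minimality, the direction $W_1$ of the first edge differs from $W$, and the direction $W_2$ of the last edge differs from $W'$.

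The segment from $a$ to $a'$ cannot contain a whole link. So one of its ends, say $a$, is a new vertex. The vectors $W,W_1$ are two of the three directions at $a$, so at least one of them is new. They span $\Pi$, and by (b) no other direction of the circuit lies in $\Pi$. It follows that
$$W'=W_1,\qquad W_2=W.$$
Thus both $W$ and $W_1$ also occur at $a'$. By (a), $a'$ is the other vertex of the excursion containing $a$. The segment is then a single edge, so $W_1=W_2=W$. This is a contradiction.

\medskip
Therefore a clean placement exists. This completes the proof of Proposition \ref{P3}, and with it the proofs of Theorems \ref{main} and \ref{dual}. \hfill$\Box$

\end{document}
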